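# Transchromatic shearing for Lubin–Tate theories at odd primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meier, Shi and Zeng proved at the prime 2 that part of the slice spectral sequence of a height $h$ theory is a shear of that of a height $h/2$ theory. They conjectured an analogue for Lubin–Tate spectra at odd primes, for a filtration still to be found. We construct such a filtration and prove the shearing isomorphism for every odd prime, every cyclic $p$-group and every height at which that group acts.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p$, and let $E_h$ be the Lubin–Tate spectrum of the height $h$ formal group over $k$. If $h=m(p-1)p^{n-1}$, the automorphism group of this formal group contains a cyclic group $G=C_{p^n}$. We regard $E_h$ as a cofree genuine $G$-spectrum.

### Previous results

For $p=2$, Meier–Shi–Zeng [MSZ, Theorem A] identified the slice spectral sequence of $BP^{((G))}\langle m\rangle$ above the line of slope 1 with a shear of that of $BP^{((G/C_2))}\langle m\rangle$. Quinn–Zhu [QZ] constructed the maps from these spectra to $E_h$. Periodicity theorems and further differentials appear in [D+] and [Wu]. All of this rests on Real bordism and is confined to $p=2$.

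For odd $p$, [MSZ, Conjecture 1.6] predicts a filtration of $E_h$ whose spectral sequence above the line of slope $p-1$ is a shear of that of $E_{h/p}$. The following is known at odd primes.

- Hopkins and Miller computed the case $h=p-1$; see [Na] and [HSW].
- Hill, Hopkins and Ravenel announced the $C_p$-action and differentials at heights divisible by $p-1$, and proposed studying $C_9$ acting on $E_6$ [HHR2].
- Belmont–Ray [BR] study the $E_2$-page in that case.

A solution of the 3-primary Kervaire problem, which motivated the conjecture, is announced in [OAI]. I know only its abstract, which does not address shearing. I know of no proof of the conjecture for any odd prime.

### New results

From now on $p$ is odd and $m\ge1$ is fixed. A decreasing filtration $F_\bullet$ of a $G$-spectrum gives a spectral sequence with $E_2^{s,t}=\pi^G_{t-s}\mathrm{gr}^tF$. Put $(DX)_t=X_{\lceil t/p\rceil}$, and write $P_t$ for the regular slice cover.

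**Theorem A.** For each $n\geq1$ put $h=m(p-1)p^{n-1}$ and $c=(p-2)mp^{n-1}$. There are complete exhaustive filtrations $F_\bullet E_h$ by genuine $C_{p^n}$-spectra with the following properties.

**(a)** The underlying Borel filtration is the Whitehead filtration. The resulting map to the homotopy fixed point spectral sequence is an isomorphism on $E_2^{s,t}$ when $t-s\ge0$ and $s\le(p-1)(t-s)$.

**(b)** There are maps $P_tE_h\to F_tE_h\to P_{t-c}E_h$ over $E_h$.

**(c)** For $1\le j<n$ there is an equivalence of filtered genuine $C_{p^{n-j-1}}$-spectra
$$\Phi^{C_{p^{j+1}}}F_\bullet E_h\simeq D^j\,\Phi^{C_p}F_\bullet E_{h/p^j}.$$

**(d)** For $1\le j<n$ there is a shearing isomorphism $d_{p^jr-(p^j-1)}\leftrightarrow d_r$ between

- the region $t-s\ge0$, $s>(p^j-1)(t-s)+c$ for $E_h$, and
- the region $t-s\ge0$, $s>c/p^j$ for $E_{h/p^j}$.

That is, the $E_2$-terms agree after multiplying $t$ by $p^j$ and keeping $t-s$ fixed, and the differentials with sources in these regions correspond.

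**(e)** Given $n$, smash the filtrations of all the $E_{h/p^j}$ with $S^{2a-a\lambda}$, where $\lambda$ is a faithful complex character and $a$ is a sufficiently large power of $p$. The results are again filtrations of the same spectra refining the Whitehead filtration. They satisfy (c), and they satisfy (d) with $c$ replaced by $0$.

Parts (d) and (e) with $j=1$ prove the conjecture, strictly above the boundary line and with one correction. The conjecture is printed with $d_{pr-1}$, but multiplying $t$ by $p$ gives $d_{pr-(p-1)}$. The two agree at $p=2$, where also $c=0$.

The filtration depends on choices. I do not claim that it is multiplicative or that it equals the slice filtration. Parts (a) and (b) relate it to the two standard filtrations.

The main step concerns the usual Tate tower. Bidegrees are written $(t-s,t)$.

**Theorem B.** For each power $q$ of $p$ there is an explicit filtered $E_\infty$-ring $\hat M_q$ with $C_q$-action, such that
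$$\pi_{**}\mathrm{gr}\,\hat M_q\cong k[[s_1,\dots,s_{mq-1}]][\delta^{\pm1}]\otimes\textstyle\bigwedge(\epsilon_1,\dots,\epsilon_{mq})[\mu].$$
Here $|s_i|=(0,0)$, $|\delta|=(2,2p)$, $|\epsilon_i|=(-1,-2)$ and $|\mu|=(2,0)$. There are $C_q$-equivariant filtered maps
$$\varphi:D\hat M_q\to \hat M_{pq}^{\,tC_p},\qquad \Psi:\hat M_q\to(\tau_{\ge\bullet}E_{m(p-1)q})^{tC_p}.$$
On $\pi_{**}\mathrm{gr}$, each is the ring map that inverts $\mu$.

We also obtain an odd-primary analogue of the Slice Differentials Theorem of [HHR1].

**Corollary C.** Put $q=p^{n-1}$. The spectral sequence of $\Phi^GF_\bullet E_h$ has $E_2$-term $A_1\otimes\bigwedge(y_1,\dots,y_m)[\mu]$. Here $A_1$ is a graded complete regular local ring of permanent cycles, with parameters $\xi_1,\dots,\xi_{m-1}$ and a unit $\xi_m$. Up to scalars, the differentials are generated by
$$d_{2q(p^i-1)+1}\,\mu^{p^{i-1}}=y_i,\qquad d_{2q(p-1)(p^i-1)+1}\big(y_i\mu^{(p-1)p^{i-1}}\big)=\xi_i\qquad(1\le i\le m).$$

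For example, the differentials $d_5,d_9$ of $E_2^{hC_3}$ reappear as $d_{13},d_{25}$ for $E_6^{hC_9}$.

The ring $\hat M_q$ is a completion of $THH(\mathbb F_p)$ with coefficients in a cyclic tensor power, as in the polygonic spectra of [KMN]. The comparison with $E_h$ uses an odd-primary version of the twisted monoid rings of [HHR1]. Propositions 3.2 and 3.3 are a form of the description announced by Hill–Hopkins–Ravenel. They are proved here, and no unpublished result is assumed.

## 2. Conventions and quoted results

Actions are Borel until §8. For a filtered spectrum $X$ put $\pi_{d,t}X=\pi_dX_t$. We call $d$ the stem and $t$ the weight. The structure maps are multiplication by a class $\kappa$ of bidegree $(0,-1)$, and a bar denotes passage to $\mathrm{gr}$. Unfiltered rings are placed in weight 0. If $\kappa$ is nilpotent in a ring, then all its modules are complete. The symbol $\doteq$ means equality up to $\mathbb F_p^\times$.

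**Tate diagonal.** There is a lax symmetric monoidal map $DX\to(X^{\otimes p})^{tC_p}$, compatible with $\mathrm{gr}$ ([NS, III.1, III.3], [AMMN, Appendix A]). For a filtered $E_\infty$-ring $Y$ with $C_p$-action, it gives the norm
$$\nu:DY\to Y^{tC_p}.$$
This is an $E_\infty$-map. It factors through $DY_{hC_p}$, because it is natural and $C_p$ acts trivially on the target.

**THH.** Let $\mathcal A=\mathbb F_p\otimes\mathbb F_p$. For a cyclic group $K=\langle\gamma\rangle$, map $\mathcal A^{\otimes K}\to\mathbb F_p^{\otimes K}$ by sending the $g$th copy of $\mathcal A$ to the factors $g$ and $g\gamma$. Subdividing the circle gives
$$THH:=THH(\mathbb F_p)=\mathbb F_p^{\otimes K}\otimes_{\mathcal A^{\otimes K}}\mathbb F_p^{\otimes K}.$$
We have $\pi_*THH=\mathbb F_p[\mu]$, and the Frobenius $THH\to THH^{tC_p}$ inverts $\mu$. As $E_\infty$-rings with circle action, $THH\simeq\tau_{\ge0}\mathbb Z^{tC_p}$ [NS, IV.4.13].

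**Hopkins–Mahowald.** An $E_2$-ring with $p=0$ in $\pi_0$ receives an $E_2$-map from $\mathbb F_p$ [MNN, §4].

**Operations.** Let $Y$ be a filtered $E_\infty$-ring with an $E_2$-map from $\mathbb F_p$. Homology classes of extended powers give Dyer–Lashof operations on $\pi_{**}Y$, which multiply weights by $p$.

- In stem $2s-1$, put $Q=Q^s$ and $b\doteq\beta Q^s$. These are $E_2$-operations. The operation $b$ comes from a bottom cell, so it does not depend on the map from $\mathbb F_p$.
- In stem $2s$, put $Q'=Q^{s+1}$. This operation is additive.

The Adem relation $bQ\doteq Q'b$ holds in $\mathbb F_p\otimes\mathrm{Free}_{E_\infty}(S^{2s-1})$. It therefore holds in $Y$, since the evaluation map is $E_2$ and $b$ is spherical.

**The dual Steenrod algebra.** The two units of $\mathcal A$ give two pairs of generators of $\mathcal A^*(BC_p)$. They are related by
$$x_R=\xi(x_L)=\sum_{i\ge0}\xi_ix_L^{p^i},\qquad \epsilon_R-\epsilon_L=\tau(x_L)=\sum_{i\ge0}\tau_ix_L^{p^i},\qquad \xi_0=1.$$
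By Steinberger's theorem [BMMS, III.2.3], for one of the two units we have $Q\tau_{i-1}\doteq\tau_i$ and $b\tau_{i-1}\doteq\xi_i$. We always use that unit, and we normalize $b$ so that $b\tau_{i-1}=\xi_i$.

**Notation.** Write $E=E_h$ and $G=\langle\gamma\rangle$, and put
$$q=p^{n-1},\quad \zeta=\gamma^q,\quad C=\langle\zeta\rangle,\quad K=G/C,\quad f=mq,\quad w_i=2(p^i-1).$$
Let $\Lambda=\pi_*E$, with homogeneous maximal ideal $\mathfrak m$. Elements are taken homogeneous, and $\mathrm{tr}=\sum_{g\in C}g$. Finally, put
$$R=(\tau_{\ge\bullet}E)^{tC},\qquad\text{so that}\quad \pi_{d,t}\bar R=\hat H^{t-d}(C;\Lambda_t).$$
This is a complete filtered $E_\infty$-ring with $K$-action.

## 3. The action on coefficients

Fix a $p$-typical complex orientation $x$ of $E$. For $g\in\{\gamma,\zeta\}$ write $gx=\theta_g(x)$, and let $t_i(g)\in\Lambda_{w_i}$ be the coefficient of $x^{p^i}$. Put
$$I_i(g)=\big(p,\ ga-a\ (a\in\Lambda),\ t_1(g),\dots,t_i(g)\big),\qquad h_\gamma=m,\quad h_\zeta=f.$$

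The group $G$ acts trivially on $\Lambda/\mathfrak m=k[u^{\pm1}]$. Let $\Omega$ be the cotangent space of $\Lambda/p$ at the point $u=1$. It has dimension $h$. For even $w$ prime to $p$, the differential identifies $(\Lambda/(p,\mathfrak m^2))_w$ with $\Omega$.

**Lemma 3.1.**

1. We have $v_1\in I_0(g)$. The ideal $I_i(g)$ and the class of $t_{i+1}(g)$ modulo $I_i(g)$ do not depend on $x$.
2. We have $I_{h_g-1}(g)=\mathfrak m$, and $t_{h_g}(g)$ is a unit.
3. The elements $dt_i(g)$, $i\le h_g$, generate $\Omega$ as a $k[g]$-module.

*Proof.* Modulo $I_0(g)$, the series $\theta_g$ is an automorphism of the formal group law. By rigidity of endomorphisms it generates a copy of the cyclotomic ring $\mathbb Z_p[g]$. There $\pi=g-1$ satisfies $\pi^e=p\cdot\text{unit}$, with $e=h/h_g\ge2$.

The leading term of an endomorphism in characteristic $p$ has degree a power of $p$. Hence $\pi(x)\equiv t_{i+1}(g)x^{p^{i+1}}+\cdots$ modulo $I_i(g)$. This proves (1).

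Modulo $\mathfrak m$, the endomorphism $\pi$ has height $h_g$. Modulo $I_{h_g-1}(g)$, the series $[p](x)$ starts in degree $p^h$. These two facts prove (2).

By (2), the image of $\mathfrak m$ in the coinvariants of $\Omega$ is spanned by the $dt_i(g)$ with $i<h_g$. The differential of the unit $t_{h_g}(g)$ supplies the remaining direction. Nakayama's lemma gives (3). ∎

Let $\bar\rho=\mathbb Z[C]/(\mathrm{tr})$, with generator $a$, and let $U=\mathrm{Sym}(\bar\rho)$. The monomial basis shows that $\mathrm{Sym}(\mathbb Z[C])$ has Tate cohomology $\mathbb F_p[Na][\mu^{\pm1}]$, where $Na=\prod_g ga$. Multiplication by $\mathrm{tr}(a)$ is zero on it. Therefore
$$\hat H^*(C;U)=\mathbb F_p[Na][\mu^{\pm1}]\{1,[a]\},\tag{3.1}$$
where $[a]$ is the odd class represented by $a$. In particular, $\mathrm{Sym}^{pj}\bar\rho$ has no odd Tate cohomology.

The centralizer of $\zeta$ in the stabilizer group contains $\Theta=\mathbb F_{p^f}^\times$, which acts faithfully on $(\Lambda/\mathfrak m)_2$.

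**Proposition 3.2.** There are $\Theta$-invariant elements $u_i\in\Lambda_{w_i}$, $1\le i\le f$, with
$$\mathrm{tr}\,u_i=0,\qquad u_i\equiv\pm t_i(\zeta)\pmod{I_{i-1}(\zeta)+\mathfrak m^2}.$$

*Proof.* We use homogeneous $p$-typical curves on the formal group, over $\Lambda$ and over its quotients. They form a module over the Witt vectors, with operators $\mathsf F,\mathsf V$ and a semilinear $C$-action. The operator $\mathsf V$ is injective, and its image consists of the curves with zero tangent vector.

Choose a curve $\omega$ with tangent vector 1. Define curves $\sigma_g$ and $o$ by
$$(g-1)\omega=\mathsf V\sigma_g,\qquad o=\mathsf F\omega+\sum_{g\in C}\sigma_g.$$
Then $\mathrm{tr}\,\sigma_\zeta=0$ and $\sigma_{g\zeta}-\sigma_g=g\sigma_\zeta$. Replacing $\omega$ by $\omega-\mathsf Vy$ replaces $o$ by $o-\mathrm{tr}\,y$.

*A universal identity.* Write $\{a\}$ for the Teichmüller lift. In $W(U)$ we have $\mathrm{tr}\{a\}=\mathsf V\alpha$ for an invariant $\alpha$. Applying $\mathsf F$ shows that $\{a^p\}-\alpha$ has trace zero. Its components lie in the modules $\mathrm{Sym}^{p^j}\bar\rho$ with $j\ge1$. By (3.1) and successive approximation, $\{a^p\}=\alpha+(\zeta-1)\alpha'$ for some $\alpha'$ with components in the same modules.

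For any trace-zero element $a$ of the base ring, specialize $\alpha,\alpha'$ and put
$$s(a)=\{a\}\omega+\mathsf V\big(\zeta(\alpha')\sigma_\zeta\big).$$
We compute
$$\mathrm{tr}(\{a\}\omega)=\mathsf V\Big(\alpha\,\mathsf F\omega+\sum_g\{ga^p\}\sigma_g\Big)=\mathsf V\big(\alpha o-\mathrm{tr}(\zeta(\alpha')\sigma_\zeta)\big).$$
So $s(a)$ has tangent vector $a$, and
$$\mathrm{tr}\,s(a)=\mathsf V(\alpha o).\tag{3.2}$$
The components of $\alpha$ and $\alpha'$ lie in the ideal generated by the conjugates of $a$. The first component of $\alpha$ is $a^p$ modulo $I_0(\zeta)$.

*Induction.* We claim that for each $r$ we can choose $\omega$ with $o\equiv0$ modulo $\mathfrak m^r$. This is vacuous for $r=0$. Assume it for $r$, and work over $\Lambda/\mathfrak m^{r+1}$.

If $a\in\mathfrak m$ has trace zero, then $\alpha o=0$. So $s(a)$ has trace zero, and it vanishes modulo $\mathfrak m$. Start with $\omega_1=\sigma_\zeta$. Let $u_i$ be the tangent vector of $\omega_i$, and for $i<f$ define $\omega_{i+1}$ by
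$$\mathsf V\omega_{i+1}=\omega_i-s(u_i).$$
Modulo $\mathfrak m$, the endomorphism $\zeta-1$ has height $f$. Inductively, every $\omega_i$ has trace zero, $u_i\in\mathfrak m$ for $i<f$, and $u_f$ is a unit.

Write $s(u_f)-\omega_f=\mathsf Vy$. By (3.2), $\mathrm{tr}\,y=\alpha o$, where $\alpha$ is now an invariant unit. So $o$ is a trace, and changing $\omega$ proves the claim for $r+1$.

*Conclusion.* Modulo $(I_0(\zeta),u_1,\dots,u_{i-1})$ we have $(\zeta-1)\omega=\mathsf V^i\omega_i$. Hence $u_i\equiv\pm t_i(\zeta)$ modulo $I_{i-1}(\zeta)$.

Lift $u_i$ to $\Lambda$, so that its trace lies in $\mathfrak m^{r+1}$. For large $r$, the Artin–Rees lemma over $\Lambda_0^C$ shows that this is the trace of an element of $\mathfrak m^2$. Subtract that element and average over $\Theta$. Averaging preserves the congruence by Lemma 3.1(1). ∎

The $du_i$ generate $\Omega$ over $k[C]$ and have trace zero. So the $h$ elements $\zeta^jdu_i$, $0\le j\le p-2$, form a basis. The coinvariants $\Omega_C$ thus have dimension $mq$. By Lemma 3.1(3) for $\gamma$,
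$$\Omega_C\text{ is a free }k[K]\text{-module on }dt_1(\gamma),\dots,dt_m(\gamma).\tag{3.3}$$

For a trace-zero element $a$ of degree $pd+p-2$, with $d$ odd, let $[a]\in\pi_{**}\bar R$ denote its class in stem $d$. Every element of that bidegree has this form.

**Proposition 3.3.** The norm $\nu$ embeds $\Lambda/I_0(\zeta)$ in $\pi_{**}\bar R$. Its image is $A\cong k[[s_1,\dots,s_{f-1}]][\delta^{\pm1}]$. Suppose that $a_1,\dots,a_f$ have trace zero and degrees $\equiv-2\pmod{2p}$, and that their differentials span $\Omega_C$. Then
$$\pi_{**}\bar R=A\otimes\textstyle\bigwedge([a_1],\dots,[a_f])[\mu^{\pm1}].$$

*Proof.* Multiply by norms of units so that each $a_i$ has degree $-2$. The $\zeta^ja_i$ with $j\le p-2$ are then a basis of $(\Lambda/(p,\mathfrak m^2))_{-2}$. Hence $\Lambda$ is the completion of $W(k)\otimes U^{\otimes f}$ at a $C$-fixed homogeneous point.

Apply the argument for (3.1) to each factor in turn. It shows that the Tate cohomology of $W(k)\otimes U^{\otimes f}$ is $k[Na_i]\otimes\bigwedge([a_i])[\mu^{\pm1}]$. Localization and completion at the point are flat base changes over the Noetherian ring of invariants, so they commute with Tate cohomology. Since $Na=a^p$ for invariant $a$, the resulting completion is the one defined by norms. ∎

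Next consider the total $C_p$-power operation on even-degree classes, normalized by the Thom classes of $x$. Let $z\in E^2BC_p$ be the Euler class. The transfer ideal vanishes modulo $(p,v_1,z^p)$. Using invariance under $\mathrm{Aut}(C_p)$, we get a ring map
$$\Pi(a)=a^p+z^{p-1}Q_{\rm alg}(a),\qquad Q_{\rm alg}(a)\in\Lambda/(p,v_1).$$

**Lemma 3.4.** Write $I_i=I_i(\gamma)$ and $t_i=t_i(\gamma)$. For $i\ge1$ we have $Q_{\rm alg}t_i\equiv-t_{i+1}$ modulo $I_i$, and $Q_{\rm alg}(I_{i-1}+\mathfrak m^2)\subset I_i+\mathfrak m^2$.

*Proof.* Modulo $(I_1,z^p)$, the element $\gamma$ fixes $z$ and the Thom classes, so it commutes with $\Pi$. On $\mathbb{CP}^\infty$ write $\Pi(x)=g(x)=x^p+z^{p-1}g_1(x)$. Restriction to $S^2$ gives $g_1(x)=-x+\cdots$.

Write $\theta_\gamma=\sum\theta_jx^j$. Modulo $I_i$ we have
$$g(\theta_\gamma(x))=\sum_j\Pi(\theta_j)g(x)^j,\qquad \theta_\gamma(x)=x+t_{i+1}x^{p^{i+1}}+\cdots.$$
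Subtract $g(x)$ and compare coefficients of $z^{p-1}x^{p^{i+1}}$. This gives the first claim. The second follows from the first, from additivity, and from $Q_{\rm alg}(aa')=a^pQ_{\rm alg}a'+a'^pQ_{\rm alg}a$. ∎

## 4. Framings

Put $d_i=2p^{i-1}-1$. The free $p$-local $E_2$-ring on $S^{d_i}$ is graded by rank. Its bar construction has homology $\mathbb Z_{(p)}[\sigma]$, with $\sigma$ primitive of rank 1. Let $T_i$ be the cobar construction on the subcoalgebra of ranks less than $p$.

Bar and cobar are inverse on connected graded objects. So $T_i$ is a graded $E_1$-ring mapping to the free $E_2$-ring, and $\mathbb S\otimes_{T_i}\mathbb S$ has cells $1,\sigma,\dots,\sigma^{p-1}$. The homology of $T_i$ is the Ext algebra of a truncated polynomial algebra:
$$H_*T_i=\textstyle\bigwedge(y_i)[\xi_i].$$
The rank $p$ part is a sphere. It maps to the bottom cell in rank $p$ of the free $E_2$-ring, so $\xi_i=by_i$ is spherical.

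Ordered multiplication gives an $E_1$-map from $T=\bigotimes_iT_i$ to the free $E_2$-ring on $\bigvee_iS^{d_i}$. Thus $y_i\mapsto\tau_{i-1}$ defines an $E_1$-map $T\to\mathcal A$, and $\mathbb F_p\otimes T\simeq\mathcal A$.

Filter $T_i$ by giving $y_i$ weight $w_i$, and call the result $T_i^{\rm fil}$. For $N\le\infty$ put
$$S_N=\Big(\bigotimes_{i\le N}T_i^{\rm fil}\Big)^{\otimes K},\qquad \mathcal U_N=\mathbb F_p^{\otimes K}\otimes_{T^{\otimes K}}S_N,$$
where $T_i$ acts through its augmentation for $i>N$. Since $\mathcal A\otimes_T\mathbb S=\mathbb F_p$, we have $\bar{\mathcal U}_N=THH\otimes\bar S_N$. Hence
$$\pi_{**}\bar{\mathcal U}_N=H_N\otimes\textstyle\bigwedge(gy_i)[\mu],\qquad H_N=\mathbb F_p[g\xi_i]\qquad(g\in K,\ i\le N).\tag{4.1}$$

Let $Y$ be a filtered $E_\infty$-ring with $K$-action and an equivariant $E_\infty$-map $\iota:THH\to\mathrm{gr}^0Y$. Using the vertex $1$ of the subdivided circle, form
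$$Y_0^+=Y_0\times_{\mathrm{gr}^0Y}\mathbb F_p.$$
Suppose given an $E_2$-map $\eta:\mathbb F_p\to Y_0^+$. The edge from $1$ to $\gamma$ lifts $\gamma\eta$ to $Y_0^+$ as well. We obtain an $E_2$-map $(\eta,\gamma\eta):\mathcal A\to Y_0^+$, and hence classes $\tau_{i-1}\in\pi_{d_i}Y_0^+=\pi_{d_i}Y_1$.

An **$N$-framing** of $Y$ consists of $\iota$, $\eta$, and lifts $y_i\in\pi_{d_i,w_i}Y$ of these classes, with $y_i=0$ for $i>N$. If $\kappa$ is nilpotent, an $\infty$-framing gives an $N$-framing for all large $N$, by replacing the later $y_i$ by zero.

**Lemma 4.1.** An $N$-framing gives an equivariant $E_1$-map $S_N\to Y$ and an equivariant map of right $S_N$-modules $\mathcal U_N\to Y$. On $\mathrm{gr}^0$ the latter is $\iota$. On (4.1) it is therefore the ring map determined by $\iota(\mu)$, $g\bar y_i$ and $g\,b\bar y_i$.

*Proof.* The $y_i$ define an $E_1$-map $\bigotimes_{i\le N}T_i^{\rm fil}\to Y$. Choose paths from $y_i$ to $\tau_{i-1}$. Since $T$ maps through a free $E_2$-ring, these paths identify the two resulting $E_1$-maps $T\to Y_0^+$.

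Take $K$-fold tensor powers and multiply in $Y$. The map from $\mathcal A^{\otimes K}$ factors through $\eta^{\otimes K}:\mathbb F_p^{\otimes K}\to Y$. This gives the map from $\mathcal U_N$.

The space of $E_1$-maps $T\to\mathbb F_p$ is contractible. So in $\mathrm{gr}^0Y$ our identification is the one given by the edge, and the induced map on $THH$ is $\iota$. ∎

## 5. A framing of the Tate tower

**Proposition 5.1.** The ring $R$ has an $\infty$-framing with $\bar y_i=[a_i]$ and $b\bar y_i\doteq\nu(a_i)$, where
$$a_i\doteq t_i(\gamma)\pmod{I_{i-1}(\gamma)+\mathfrak m^2}\qquad(1\le i\le m).\tag{5.1}$$
Moreover, $\kappa$ is nilpotent in $R$.

*Proof.* Take $\iota$ to be $THH\to\mathbb Z^{tC}\to\mathrm{gr}^0R$. Let $R'$ be the summand of $R$ fixed by the central subgroup $\mathbb F_p^\times$ of the stabilizer group. Its graded pieces vanish in weights not divisible by $2p-2$. We construct the framing in $R'$.

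**Step 1: the map $\eta$.** The nullhomotopy of $p$ in $\mathbb Z^{tC}$ lifts $p$ to a class $\tilde p\in\pi_0R_1$. We show that $\tilde p=0$.

Put $u=u_f$ and $w=w_f$. Since $\mathrm{tr}\,u=0$, the element $u$ defines a map $\bar\rho\to\Lambda_w$. The generator of $\pi_w(\Sigma^wH\bar\rho)_{hC}=\mathbb Z/p$ extends over $\Sigma^w\mathbb S/p$. Because $E$ is even, the image of this extension in $(\Sigma^wH\Lambda_w)_{hC}$ lifts to $(\tau_{\ge w}E)_{hC}$.

Applying $\nu$ gives a nullhomotopy of $p\nu(u)$ in $R_{pw}$. By naturality, its image in $\mathrm{gr}^{pw}R$ factors through $(\Sigma^{pw}H\mathrm{Sym}^p\bar\rho)^{tC}$. This spectrum has $\pi_{w+1}=0$ by (3.1). So the image agrees with the nullhomotopy coming from $\mathbb Z^{tC}$. Thus $\tilde p\,\nu(u)=0$. Since $\nu(u)$ is a unit, $\tilde p=0$.

It follows that $p=0$ in $\pi_0R_0'^+$. The Hopkins–Mahowald theorem supplies $\eta$.

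**Step 2: the lifts.** For a trace-zero $a\in\Lambda_{w_i}$ we claim that
$$Q[a]=0,\qquad b[a]\doteq\nu(a)\qquad\text{in }\pi_{**}\bar R.\tag{5.2}$$
Both $\eta$ and $\gamma\eta$ factor through $\mathbb Z^{tC}$ on $\mathrm{gr}^0$. So we may compute in the Tate construction on the graded Eilenberg–Mac Lane ring of $U$.

By (3.1), $Q[a]$ lies in a zero group and $b[a]$ is a multiple of $\nu(a)$. To see that the multiple is nonzero, map $U$ to $\mathbb F_p[a]$ with trivial action. Then $[a]$ becomes $a\epsilon x^l$ for some $l\geq0$, where $\epsilon,x$ generate $H^*(C;\mathbb F_p)$. We have $b(a\epsilon x^l)\doteq a^p\beta P^l(\epsilon x^l)=a^px^{pl+1}\ne0$. This proves (5.2).

By sparseness, $\tau_0\in\pi_1R'_1$ lifts to a class $y_1$ of weight $w_1$. Given $y_i$, equation (5.2) and sparseness show that $Qy_i$ lifts to weight $pw_i+2p-2=w_{i+1}$. By Steinberger's formula we obtain a lift $y_{i+1}$ of $\tau_i$ with
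$$Qy_i\doteq\kappa^{2p-2}y_{i+1}.\tag{5.3}$$
Write $\bar y_i=[a_i]$.

**Step 3: the case $i=1$ of (5.1).** The weight 0 stage of $\mathcal U_\infty$ is $\mathbb F_p^{\otimes K}$, where $\sum_gg\tau_0=0$. So $\sum_gg\bar y_1$ is hit by a differential. By (4.1), the only possible source is $\mu$. Hence $d_{2p-1}\mu\doteq\sum_gg\bar y_1$ in the spectral sequence of $R$.

There is also the classical differential $d_{2p-1}\mu\doteq[t_1(\zeta)]$. It comes by naturality from $\mathbb S\to E$: the operation $P^1$ is nonzero on $H^2(C;\mathbb F_p)$, and $\alpha_1$ is represented by the cocycle $t_1$. There are no shorter differentials, by sparseness.

Applying $b$ and (5.2) gives
$$\sum_{j<q}\gamma^ja_1\doteq t_1(\zeta)=\sum_{j<q}\gamma^jt_1(\gamma)\pmod{I_0(\zeta)}.$$
By (3.3), the kernel of $\sum_{j<q}\gamma^j$ on $\Omega_C$ is $(\gamma-1)\Omega_C$. This proves (5.1) for $i=1$.

**Step 4: a bound on short torsion.** Let $\mathfrak a\subset\pi_{**}\bar R$ be the ideal generated by the odd classes, and put $\ell=2p(p-1)$.

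*Claim. Suppose $f\ge2$ and $\alpha\in\pi_{d,pd}R$, with $d$ even. If $\kappa^\ell\alpha\in\nu(\mathfrak m)^2\pi_{**}R$, then $\bar\alpha\in\nu(I_1(\zeta)+\mathfrak m^2)+\mathfrak a$.*

The elements $\nu u_1,\dots,\nu u_{f-1}$ are regular parameters of $A$. Let $R_{(f)}$ be the Koszul quotient of $R$ by them. For $2\le j<f$, define $R_{(j)}$ in the same way with $\nu u_j$ replaced by its square. These modules are $\Theta$-equivariant, and the image of $\alpha$ in each is killed by $\kappa^\ell$. It suffices to show that the $A$-component of $\bar\alpha$ vanishes in each of them.

Suppose it is nonzero in $R_{(j)}$. Multiply by a norm so that it becomes $\nu u_j$, and average over $\Theta$. We obtain a nonzero invariant class of weight $pw_j$ killed by $\kappa^\ell$. So $\bar R_{(j)}$ has nonzero invariants in some weight in $[pw_j-\ell,\,pw_j)$.

Apply Proposition 3.3 to the $u_i$. Modulo $pw_f$, the weights of invariants have the form
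$$\sum_{i\in J}w_i+e\,pw_j,\qquad J\subset\{1,\dots,f\},\quad e\in\{0,1\},$$
with $e=0$ if $j=f$. Since $w_{i+1}>pw_i$, all these numbers lie in $[0,pw_f)$. Those below $pw_j$ are at most $w_1+\dots+w_j<pw_j/2$. But $pw_j/2>\ell$ for $j\ge2$, so none lies in the interval above. This contradiction proves the claim.

**Step 5: the inductive step of (5.1).** Assume (5.1) for some $i<m$. Then $a_i\in\mathfrak m$. By (5.3) and the Adem relation,
$$\kappa^\ell\,by_{i+1}\doteq Q'(by_i).$$
By (5.2) and sparseness, $by_i\doteq\nu(a_i)+\kappa^{2p-2}v$ for some $v$. We treat the two terms separately.

We have $Q'(\kappa^{2p-2}v)=\kappa^\ell Q'v$. The weight of $v$ is not divisible by $2p$, so $\bar v\in\mathfrak a$. Consider the $E_\infty$-map $\bar R\to H(\Lambda/I_0(\zeta))^{tC}$. It kills products of two odd classes and is injective on $A[\mu^{\pm1}]$. So its kernel in even stems is the even part of $\mathfrak a$. By naturality, $Q'\bar v\in\mathfrak a$.

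For the other term, consider the extended power $(S^{w_i})^{\otimes p}_{h\Sigma_p}$. Its first three $p$-local cells have dimensions $pw_i$, $w_{i+1}-1$ and $w_{i+1}$. On this skeleton, the total power of $a_i$, as a map to $\tau_{\ge pw_i}E$, is
$$a_i^p\cdot(\text{Thom class})+a'\cdot(\text{projection to the top cell}),$$
where $a'\doteq Q_{\rm alg}a_i$ modulo $(p,v_1)$. Apply the $E_\infty$-map $\nu$ and evaluate on the top homology class. For a suitable choice of that class and some $\phi\in\pi_{2p-2,0}R$, we get
$$Q'\nu(a_i)=\phi\,\nu(a_i)^p+\kappa^\ell\nu(a').$$

Step 4 now applies to a unit multiple of $by_{i+1}$ minus $\nu(a')+Q'v$. It gives
$$a_{i+1}\doteq Q_{\rm alg}a_i\pmod{I_1(\zeta)+\mathfrak m^2}.$$
Since $I_1(\zeta)\subset I_1(\gamma)$, Lemma 3.4 yields (5.1) for $i+1$.

**Step 6: nilpotence.** Put $\xi(x)=x+\sum_i(by_i)x^{p^i}$. Since $\gamma^q\eta\simeq\eta$, the composite $\gamma^{q-1}\xi\circ\cdots\circ\xi$ becomes $x$ in weight 0.

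Modulo $\kappa$ and $\nu(\mathfrak m)$, this composite is the $q$th iterate of $x+(\text{unit})x^{p^m}+\cdots$. So its coefficient of $x^{p^{mq}}$ is a unit in $A$, and hence in $R$ by completeness. A power of $\kappa$ kills this unit. ∎

## 6. The models

Let $V=\mathbb F_p^r$. Filter the cosimplicial ring of $\mathbb F_p$-valued functions on $V^\bullet$ by polynomial degree, placing degree $j$ in weight $-2j$. This makes $\mathbb F_p^{hV}$ a filtered $E_\infty$-ring.

Its associated graded is the cobar complex of a primitively generated truncated polynomial algebra. The homotopy of that complex is
$$\textstyle\bigwedge(\epsilon_1,\dots,\epsilon_r)[z_1,\dots,z_r],\qquad |\epsilon_j|=(-1,-2),\quad |z_j|=(-2,-2p),$$
where $z_j=\beta\epsilon_j$. The spectral sequence collapses, by comparison with $H^*(V;\mathbb F_p)$.

Invert all nonzero $\mathbb F_p$-linear combinations of the $z_j$. Call the resulting filtered ring $B_r$, and the corresponding localization of $\mathbb F_p[z_1,\dots,z_r]$ the ring $Z_r$. Then
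$$\pi_{**}B_r=Z_r\otimes\textstyle\bigwedge(\epsilon_j)[\kappa].$$
All of $\pi_{**}\bar B_r$ lies in the range $t\ge pd$. So $\mathrm{gr}^0B_r$ is coconnective, and $(B_r)_0\to(B_r)_{-\infty}$ is an equivalence on connective covers.

The ring $(B_r)_{-\infty}$ is the geometric $V$-fixed points of Borel $\mathbb F_p$. It receives two $E_\infty$-maps from $\mathbb F_p$: the unit $\eta_L$ and the norm $\eta_R$. These lift uniquely to a filtered $E_\infty$-map $\mathcal A\to B_r$. On $\mathrm{gr}^0$, this map factors uniquely through $\mathbb F_p$.

The next computation is essentially Mùi's [Mu].

**Lemma 6.1.** In $B_r$ we have $\xi_i=0$ and $\tau_{i-1}=0$ for $i>r$. For $i\le r$ these classes lift uniquely to weights $pw_i$ and $w_i$. Moreover:

1. $\xi(x)\in Z_r[x]$ has unit leading coefficient, and its roots are the $\mathbb F_p$-span of the $z_j$.
2. $d\xi_1,\dots,d\xi_r$ form a basis of the Kähler differentials of $Z_r$.
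3. $\tau_0,\dots,\tau_{r-1}$ form a basis of the $Z_r$-span of the $\epsilon_j$.

*Proof.* On the cohomology of a space, $\eta_R$ is the total power operation for the regular $V$-set, divided by a power of the Euler class. Degree considerations give the vanishing statement and the leading coefficient.

Restrict the total power of a reduced class on $BC_p$ to the graph of a homomorphism $V\to C_p$. The result is the norm of the restriction of the class to a point, so it is zero. Hence $\xi(z_j)=0$ and $\epsilon_j+\tau(z_j)=0$.

The first equation gives (1), and differentiating it gives (2). The second gives (3), because the Moore matrix $(z_j^{p^i})$ is invertible. Both equations are homogeneous in weight, which gives the lifts. They are unique because $\pi_{**}B_r$ has no $\kappa$-torsion. ∎

Define a filtered $E_\infty$-ring with $K$-action by
$$M_q=\mathbb F_p^{\otimes K}\otimes_{\mathcal A^{\otimes K}}B_m^{\otimes K}.$$
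By Lemma 6.1 it has an $m$-framing with $\eta=\eta_L$. Write $\bar B_m=\mathbb F_p\otimes J$, with $J$ a sum of graded spheres. Then
$$\bar M_q=THH\otimes J^{\otimes K},\qquad \pi_{**}\bar M_q=Z_m^{\otimes K}\otimes\textstyle\bigwedge(g\epsilon_j)[\mu].\tag{6.1}$$
The composite of the $q$ polynomials $g\xi$ has unit leading coefficient, and it becomes $x$ in weight 0. So $\kappa$ is nilpotent in $M_q$.

Fix an $\mathbb F_p$-basis $\alpha_1,\dots,\alpha_m$ of $\mathbb F_{p^m}\subset k$. Let $\mathfrak n$ be the degree 0 part of the kernel of
$$k\otimes Z_m^{\otimes K}\to k[\delta^{\pm1}],\qquad gz_j\mapsto\alpha_j\delta^{-1}.$$
Let $\mathbb S_W$ denote the spherical Witt vectors of $k$, and define
$$\hat M_q=(M_q\otimes\mathbb S_W)^\wedge_{\mathfrak n}.$$
Each bidegree of (6.1) is finitely generated over the Noetherian degree 0 part of $Z_m^{\otimes K}$. So $\hat M_q$ has the homotopy stated in Theorem B.

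**Construction of $\varphi$.** Apply the Tate diagonal to the three rings in the pushout defining $M_q$, and use $\nu$ on $\mathbb S_W$. This gives the usual Frobenius of THH with coefficients,
$$D(M_q\otimes\mathbb S_W)\to(M_{pq}\otimes\mathbb S_W)^{tC_p}.$$
It is an equivariant $E_\infty$-map. We first show that it inverts $\mu$ on $\pi_{**}\mathrm{gr}$.

As a $C_p$-spectrum, $J^{\otimes pq}$ is the sum of an induced spectrum and the $p$th tensor powers of the spheres of $J^{\otimes q}$. On each sphere, the map is the Frobenius of $THH$ tensored with the diagonal of the sphere. So it inverts $\mu$ there.

The Tate construction commutes with the sums that occur. Indeed, only finitely many dimensions appear in each weight. For sums in a single dimension, the cofiber sequence $\mathbb Z_{hC_p}\to\mathbb Z\to THH$ and the Tate orbit lemma [NS, I.2.1] reduce the question to Tate cohomology of discrete modules.

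Now we complete. Choose finitely many generators of $\mathfrak n$ for $M_{pq}$. The elementary symmetric functions of their $C_p$-conjugates generate an ideal with radical $\mathfrak n$. These functions are norms or transfers, so they lift to homotopy fixed points. Thus $\mathrm{gr}\,\hat M_{pq}$ is the limit of a $C_p$-equivariant Koszul tower, uniformly bounded below in each weight.

The Tate construction commutes with this limit. In it the transfers vanish, and the norms generate the image of the ideal $\mathfrak n$ for $M_q$. Hence $(\mathrm{gr}\,\hat M_{pq})^{tC_p}$ is the completion of the previous target at that ideal. The Frobenius therefore extends to $\varphi$, with the property stated in Theorem B.

## 7. Construction of $\Psi$

The framing of $R$ need not be an $m$-framing. We enlarge $M_q$ by a change of coordinate, so that it becomes étale over $\mathcal U_N$.

Choose $N=m+r$ with $r\ge1$, so large that $\kappa^{w_{N+1}-1}=0$ in both $R$ and $M_q$. Write $S=S_N$, $\mathcal U=\mathcal U_N$ and $H=H_N$. Proposition 5.1 gives a map $\mathcal U\to R$. On associated graded homotopy it sends $H$ into $A$.

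**Step 1: a change of coordinate.** Using $\eta_L$ on $B_r$, put
$$M'=M_q\otimes_{\mathbb F_p^{\otimes K}}B_r^{\otimes K},\qquad A'=(Z_m\otimes Z_r)^{\otimes K}.$$
Then $\pi_{**}\bar M'$ is an exterior algebra on $Nq$ generators over $A'[\mu]$. Write $(\xi,\tau)$ for the series of $B_m$, and $(\phi,\chi)$ for those of $B_r$.

Frame $M'$ by taking $\eta$ to be $\eta_R$ into the copy of $B_r$ at the vertex 1. The series $(\xi',\tau')$ of the pair $(\eta,\gamma\eta)$ satisfy
$$\xi'\circ\phi=\gamma\phi\circ\xi,\qquad \tau'\circ\phi=\tau+\gamma\chi\circ\xi-\chi.\tag{7.1}$$
These equations already hold in $B_r\otimes_{\mathbb F_p}B_m\otimes_{\mathbb F_p}B_r$. That ring has coconnective $\mathrm{gr}^0$ and no $\kappa$-torsion. So (7.1) supplies lifts $y_i=\tau'_{i-1}$ in weight $w_i$, with $by_i=\xi_i'$. By the choice of $N$, we get an $N$-framing and a map $\mathcal U\to M'$.

**Step 2: a point.** The map $H\to A\to k[\delta^{\pm1}]$ is $K$-invariant. Set $\delta=1$. By (5.1), the images of the $\xi_i$ form a series
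$$\xi'(x)=x+\sum_{i=m}^Nc_ix^{p^i},\qquad c_m\ne0.$$
Take $\xi(x)=x+c_mx^{p^m}$. We solve $\xi'\circ\phi\equiv\phi\circ\xi$ through degree $p^N$. In degree $p^{m+j}$ the equation is
$$c_m\phi_j^{p^m}-c_m^{p^j}\phi_j=(\text{an expression in }\phi_1,\dots,\phi_{j-1}).$$
It has $p^m$ distinct solutions, so we may arrange that $\phi_r\neq0$.

Choose a basis of the roots of $\phi$, and a basis of the roots of $\xi$ proportional to $(\alpha_j)$. Restoring the grading, we obtain a $K$-invariant homomorphism $A'\to k[\delta^{\pm1}]$. It extends the given map on $H$, and its restriction to $Z_m^{\otimes K}$ defines the ideal $\mathfrak n$.

**Step 3: étaleness.** Linearize (7.1) at this point and pass to $K$-coinvariants. We get
$$d\xi'\circ\phi=d\xi+d\phi\circ(\xi-\mathrm{id}),\qquad \tau'\circ\phi=\tau+\chi\circ(\xi-\mathrm{id}).\tag{7.2}$$
Since $\xi-\mathrm{id}=c_mx^{p^m}$, both systems are triangular with invertible diagonal. In each, the first $m$ equations involve only the variables of $B_m$.

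By Nakayama's lemma for $k[K]$ and a dimension count, $H\to A'$ is étale at the point. For the same reason, the $gy_i$ form a basis of the exterior generators there. Invert a $K$-invariant element of $A'$ that is nonzero at the point, and keep the names $A'$ and $M'$. We may then assume that $H\to A'$ is étale and that
$$\pi_{**}\bar M'=A'\otimes_H\pi_{**}\bar{\mathcal U}.\tag{7.3}$$

By Hensel's lemma, the point lifts uniquely to an $H$-algebra map $A'\to A$. By uniqueness this map is equivariant. With (7.3), it defines a ring map
$$\psi:\pi_{**}\bar M'\to\pi_{**}\bar R.$$

By (5.1), (3.3) and Proposition 3.3, the $\gamma^j[a_i]$ with $i\le m$ and $j<q$ are exterior generators of $\pi_{**}\bar R$. Likewise, the differentials of the $\gamma^j\nu(a_i)$ form a basis of the cotangent space of $A$ at $\delta=1$.

Now restrict $\psi$ to $\pi_{**}\bar M_q$. The first $m$ equations of (7.2), with Nakayama's lemma, show that it is surjective on cotangent spaces and on odd indecomposables. The ranks agree. So $\psi$ induces an isomorphism
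$$\pi_{**}\mathrm{gr}\,\hat M_q[\mu^{-1}]\cong\pi_{**}\bar R.\tag{7.4}$$

**Step 4: realizing $\psi$.** Consider the equivariant maps of $R$-modules
$$M'\otimes_SR\longleftarrow\mathcal U\otimes_SR\longrightarrow R.$$
The associated graded of the middle term is $THH\otimes\bar R$, whose homotopy is free over $A$. By (7.3) and the Künneth theorem over $\mathbb F_p\otimes\bar S$,
$$\pi_{**}\mathrm{gr}(M'\otimes_SR)=(A'\otimes_HA)\otimes_A\pi_{**}(THH\otimes\bar R).$$

The map $\psi$ splits off a factor $A$ of the étale $A$-algebra $A'\otimes_HA$. Lift the corresponding idempotent to $A'\otimes_{\mathbb F_p}A$, and let $\varepsilon$ be the product of its $K$-translates. The ring $A'$ lifts to $\pi_{**}M'$, and $A$ lifts to $\pi_{**}R$ by $\nu$. So we may view $\varepsilon$ as an invariant element of $\pi_{0,0}(M'\otimes R)$. Put
$$L=(M'\otimes_SR)[\varepsilon^{-1}].$$
The map $\mathcal U\otimes_SR\to L$ is an equivalence on $\mathrm{gr}$. It is therefore an equivalence, because $\kappa$ is nilpotent. We obtain equivariant maps $M'\to L\to R$ that induce $\psi$.

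It remains to complete. The invariant coefficient field $k\subset A$ gives an equivariant map $\mathbb S_W\to R$. This makes $L$ a module over $M_q\otimes\mathbb S_W$. Let $\hat L$ be the completion of $L$ at $\nu(\mathfrak m)$. Since $R$ is complete at this ideal, $L\to R$ extends to $\hat L$.

The ideal $\mathfrak n$ acts on $\pi_{**}\mathrm{gr}\,\hat L$ through $\psi(\mathfrak n)\subset\nu(\mathfrak m)$. So $\hat L$ is $\mathfrak n$-complete, and we get
$$\Psi:\hat M_q\to\hat L\to R.$$
On $\pi_{**}\mathrm{gr}$, this map is linear over $k\otimes Z_m^{\otimes K}$ and hence continuous. It agrees with $\psi$ on a dense subring, so it induces (7.4). This completes the proof of Theorem B. ∎

## 8. Proofs of Theorem A and Corollary C

### The filtration

Put
$$X^0=\tau_{\ge\bullet}E,\qquad X^j=D^{j-1}\hat M_{p^{n-j}}\quad(1\le j\le n).$$
Then $X^j$ has an action of $G/C_{p^j}$. Theorem B gives equivariant maps $X^j\to(X^{j-1})^{tC_p}$, namely $\Psi$ for $j=1$ and $D^{j-2}\varphi$ for $j\ge2$. Let $Y^j$ be the fiber of this map.

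A monomial in $\pi_{d,t}\mathrm{gr}\,\hat M_q$ with $e$ exterior factors and $\mu$-exponent $l$ satisfies $t=p(d-2l)+(p-2)e$, where $0\le e\le mq$. For $j\ge1$, Theorem B therefore gives
$$\pi_dX^j_t=0\ \text{ for }d<(t-c)/p^j,\qquad \pi_d\,\mathrm{gr}^tY^j=0\ \text{ for }d>t/p^j-3.\tag{8.1}$$

We glue the $X^j$ as in [NS, II.4]. Write $X^h$ for the cofree spectrum on $X$, and $\mathcal P^*$ for the right adjoint of $\Phi^{C_p}$. For bounded below $X$, we have $\Phi^{C_p}(X^h)\simeq(X^{tC_p})^h$ [NS, II.4.1]. Starting from $\mathbf X^n=X^n$, define filtered genuine $G/C_{p^j}$-spectra by
$$\mathbf X^j=(X^j)^h\times_{\mathcal P^*((X^j)^{tC_p})^h}\mathcal P^*\mathbf X^{j+1}.$$
Set $F_\bullet E=\mathbf X^0$. Then $\Phi^{C_{p^j}}F_\bullet E=\mathbf X^j$.

The filtration is complete by (8.1). Its colimit maps to $E$ by an underlying equivalence. The colimit has zero geometric fixed points at nontrivial subgroups, because $\kappa$ is nilpotent in each $\hat M_q$. The same holds for $E$. Indeed, $E^{tC}$ is an algebra over $R_{-\infty}=0$, and norms give ring maps from it to the higher geometric fixed points. So the filtration is exhaustive.

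### Proof of Theorem A

**(a)** By construction, the fiber of $F_\bullet E\to(X^0)^h$ has a finite filtration with quotients $(\mathcal P^*)^j(Y^j)^h$. Suppose $d\ge0$ and $t\le pd$. By (8.1), the groups $\pi_d^G$ and $\pi_{d-1}^G$ vanish on $\mathrm{gr}^t$ of each quotient. This proves (a).

**(b)** A $G$-spectrum is slice $\ge t$ exactly when each $\Phi^H$ of it is $\lceil t/|H|\rceil$-connective [HY]. So $F_tE$ is slice $\ge t-c$ by (8.1).

Suppose $l|H|>t$ and $i\ge0$. There are no nonzero $H$-maps from $S^{l\rho_H+i}$ to $\mathrm{gr}^t(X^0)^h$. By (8.1), there are none to $\mathrm{gr}^t$ of the quotients in (a) either. So $\mathrm{gr}^tF$ is slice $\le t$, and hence $E/F_tE$ is slice $\le t-1$. These two bounds give the maps in (b).

**(c)** Both sides are glued from the spectra $D^{l+j-1}\hat M_{p^{n-j-l}}$, $1\le l\le n-j$, along the same maps $\varphi$.

**(d)** Let $\mathcal F$ be the family of subgroups of $C_{p^j}$. Suppose $d\ge0$ and $t>p^jd+c$. By (8.1), all geometric fixed points of $E\mathcal F_+\wedge F_tE$ are $(d+1)$-connective. So for all $t'>t$ and $i\le d$, the map
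$$\pi_i^G(F_tE/F_{t'}E)\to\pi_i^{G/C_{p^{j+1}}}\Phi^{C_{p^{j+1}}}(F_tE/F_{t'}E)$$
is an isomorphism. These groups and their boundary maps determine the $E_2$-term at $(d,t)$ and all differentials leaving it.

The same argument compares $F_\bullet E_{h/p^j}$ with its $C_p$-geometric fixed points whenever $t>d$. Now apply (c). The functor $D^j$ multiplies weights by $p^j$, so it turns $d_r$ into $d_{p^j(r-1)+1}$.

**(e)** The homotopy fixed point spectral sequences of $E$-modules with semilinear $G$-action degenerate at a uniform finite page [MM]. Their positive filtrations are killed by $p^n$. By the Leibniz rule, the $a$th power of the Thom class of $\lambda$ is a permanent cycle when $a$ is a large power of $p$. Hence $S^{2a-a\lambda}\wedge E\simeq E$.

Choose one $a$ that works for all the $E_{h/p^j}$ and satisfies $2ap\ge c$. The twist preserves the Whitehead filtration and suspends each $\mathbf X^j$, $j\ge1$, by $2a$. So (c) persists, and the first bound in (8.1) holds with $c=0$. The proof of (d) then applies. ∎

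### Proof of Corollary C

We have $\Phi^GF_\bullet E=D^{n-1}\hat M_1$, so it suffices to compute the spectral sequence of $\hat M_1$. By Lemma 6.1, the map $\mathcal U_m\to\hat M_1$ is, on $E_2$-terms, a flat base change along a ring of permanent cycles. The same is then true on every page. At the point $\mathfrak n$ we have $\xi_1=\dots=\xi_{m-1}=0$, so these classes are parameters.

For trivial $K$, the module $\mathcal U_m$ is a tensor product over $\mathbb F_p$. The factors with $i>m$ lie in weight 0. For $i\le m$, the factor is $\mathbb F_p\otimes_{T_i}T_i^{\rm fil}$. Its spectral sequence converges to $\mathbb F_p$, and its $E_2$-term has basis
$$\sigma^ly_i^e\xi_i^r\qquad(0\le l<p,\ e\in\{0,1\},\ r\ge0).$$
For degree reasons, $\sigma^l\doteq\mu^{lp^{i-1}}$.

Differentials preserve the rank $l+e+pr$. Each positive rank contains exactly two basis elements, so they must cancel. In particular,
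$$d_{w_i+1}\sigma\doteq y_i,\qquad d_{(p-1)w_i+1}(\sigma^{p-1}y_i)\doteq\xi_i.$$
The remaining differentials follow multiplicatively. Applying $D^{n-1}$ gives the stated lengths. ∎
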